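\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\JJ}{\mathbb J}
\newcommand{\HH}{\mathbb H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\bP}{\mathbf P}
\newcommand{\se}{\mathsf e}
\newcommand{\sr}{\mathsf r}
\newcommand{\sH}{\mathsf H}
\newcommand{\sN}{\mathsf N}
\newcommand{\sD}{\mathsf D}
\newcommand{\sK}{\mathsf K}
\newcommand{\sW}{\mathsf W}
\newcommand{\vr}{\varrho}
\newcommand{\vt}{\vartheta}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\epsilon}
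\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\spec}{\operatorname{spec}}

\title{Infinitely Many Resonances of the Hydrogen Atom\\
Coupled to the Quantized Radiation Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the standard model of non-relativistic QED we construct infinitely many
resonances of the hydrogen atom at one fixed, small value of the fine structure
constant $\alpha$. They form Rydberg series which accumulate at the ionization
threshold. Their positions obey Balmer's formula with the renormalized mass.
Their radiative shifts and widths are $O(\alpha^3n^{-3})$ and are given by
Bethe's formula, uniformly in the principal quantum number $n$. For a point
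nucleus and a large ultraviolet cut off we obtain the $s$-series. For a nucleus
of small positive radius we obtain all series up to a given angular momentum.
There is no dipole approximation and no infrared regularization. Earlier
constructions require $\alpha\to0$ as $n\to\infty$.
\end{abstract}

\tableofcontents

\section{Introduction and Main Result}

\subsection{Resonances and the Ionization Threshold}

An excited atom radiates and therefore has a finite lifetime. In spectral terms,
an excited eigenvalue of the atom moves into the lower half-plane when the
coupling to the photons is switched on, and it becomes an eigenvalue of the
complex dilated Hamiltonian $H_\theta$. Such an eigenvalue is called a
\emph{resonance}. Its relation to the decay of the state is studied in
\cite{BFS2,HHH,AFFS}.

Resonances in non-relativistic QED were first constructed by Bach, Fr\"ohlich
and Sigal \cite{BFS1}, under an infrared or confinement assumption. Sigal
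\cite{Si} treated the standard model. Bach, Ballesteros and Pizzo \cite{BBP},
whose paper is our starting point, gave a construction for a non-degenerate level
by the multiscale method of \cite{Pi,BFP}. Moving atoms with finitely many
levels are treated in \cite{BFFS}, and degeneracies protected by a symmetry are
treated in the dipole approximation in \cite{HL}.

In all these works the admissible coupling depends on the level. For instance,
\cite[Theorem I.1]{Si} fixes an energy below the ionization threshold and asks
that the coupling be small compared with all gaps below that energy. The gaps of
hydrogen are of order $n^{-3}$. For a given $\alpha$ these theorems therefore
yield finitely many resonances. A neighbourhood of the threshold is also excluded
in results on the instability of excited states such as \cite{FP1}. To our
knowledge it has not been shown before that an atom coupled to the radiation
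field has infinitely many resonances.

The restriction has a physical cause. The self-energy of the electron is of
order $\alpha^3$, and the change of its mass moves the $n$-th level by an amount
of order $\alpha^3n^{-2}$. For large $n$ both exceed the level spacing, and so
do the remainders of their perturbation series at any finite order. They have to
be taken into account exactly.

\subsection{Rydberg Levels turning into Resonances}

We use atomic units. On $L^2(\RR^3)\otimes\cF$, with $\cF$ the photon Fock
space, consider
\begin{equation}\label{H}
H=\tfrac12\big(p+gA(\beta x)\big)^2+V(x)+H_f,\qquad g=\alpha^{3/2},\quad\beta=\alpha .
\end{equation}
Here $p=-i\nabla$, $H_f$ is the field energy, and
\[
A(y)=a^*(e^{-ik\cdot y}G)+a(e^{-ik\cdot y}G),\qquad
G(k)=\frac{e^{-k^2/\Lambda^2}}{2\pi|k|^{1/2}}\,\varepsilon(k),\qquad
V(x)=-\frac{\operatorname{erf}(|x|/b)}{|x|}.
\]
The variable $k$ includes the polarization index, and the polarization vectors
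$\varepsilon(k)$ are real. The number $b\in[0,1]$ is the radius of a Gaussian
nucleus; $b=0$ means $V=-1/|x|$. The operator $H_\theta$ arises from the dilation
$x\to e^\theta x$, $k\to e^{-\theta}k$. We take $\theta=i\vt$ with
$0<\vt\le\vt_0$, where $\vt_0$ is a small absolute constant, and we write
$\tau=e^{-\theta}$.

The least energy of a free electron coupled to the field, at small total momentum
$q$, is $\Sigma+q^2/2m_*+O(|q|^4)$ (Proposition~\ref{mass}). The number $m_*$ is
the renormalized mass \cite{BCFS,FP2}, and $\Sigma$ is the ionization threshold
of $H$ \cite{Gr,Sp}. Put
\[
h=\tfrac12p^2+\mu V,\qquad \mu=m_* ,
\]
so that $h/m_*$ describes the atom with the renormalized mass. Let $\se<0$ be an
eigenvalue of $h$. Since $V$ is radial, each angular momentum $\ell$ occurs at
most once in the eigenspace. For a normalized eigenvector $\vp$ with angular
momentum $\ell$ put $u(k)=e^{-i\beta k\cdot x}G(k)\cdot p\,\vp$ and
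$d_k=|k|+\beta^2k^2/2$, and define
\begin{equation}\label{F}
F_\ell=\int dk\,\Big\la u(k),\Big[\frac1{d_k}-\frac1{h-\se+|k|-i0}\Big]u(k)\Big\ra .
\end{equation}
This is Bethe's mass-renormalized level shift \cite{Be} with retardation; compare
\cite{HS}. Its imaginary part is given by Fermi's golden rule.

\begin{theorem}\label{main}
Fix $\Lambda$, $\vt$ and $\delta,\kappa>0$. There are $\alpha_0,C>0$ such that the
following holds for all $0<\alpha\le\alpha_0$. Let $\se$ be any eigenvalue of $h$
with
\begin{equation}\label{gap}
\operatorname{dist}\big(\se,\spec h\setminus\{\se\}\big)\ge\delta|\se|^{3/2}.
\end{equation}
Let $\ell$ occur in its eigenspace, and suppose that every other angular momentum
$\ell'$ occurring there satisfies
\begin{equation}\label{sep}
|F_{\ell'}-F_\ell+\tau r|\ge\delta|\se|^{3/2}\qquad\text{for all }r\ge0 .
\end{equation}
Then $|F_\ell|\le C|\se|^{3/2}$, and $H_\theta$ has an eigenvalue $E$ of geometric
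multiplicity $2\ell+1$ with
\[
\big|E-\Sigma-\se/m_*-\alpha^3F_\ell\big|\le\kappa\,\alpha^3|\se|^{3/2}.
\]
\end{theorem}

The point is that $\alpha_0$ does not depend on $\se$. The scale $|\se|^{3/2}$ is
the spacing of the Balmer levels, and the hypotheses hold along entire series.

\begin{theorem}[Rydberg series]\label{ryd}
Fix $\vt$, and consider one of the following two cases.
\begin{itemize}
\item[(a)] $b=0$ and $\Lambda\ge\Lambda_0(\vt)$. The levels are $(n,0)$ with $n\ge3$.
\item[(b)] $L$ and $\Lambda$ are arbitrary and $0<b\le b_0(L)$. The levels are
$(n,\ell)$ with $\ell\le L$, $n>\ell$ and $n\ge2$.
\end{itemize}
There are $\alpha_0,c,C>0$ such that, for $0<\alpha\le\alpha_0$, every one of these
levels gives rise to an eigenvalue $E_{n\ell}$ of $H_\theta$ of geometric
multiplicity $2\ell+1$, with
\[
\Big|\re E_{n\ell}-\Sigma+\frac{m_*}{2n^2}\Big|\le\frac{C(b^2+\alpha^3)}{n^3},\qquad
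\frac{c\,\alpha^3}{n^3}\le-\im E_{n\ell}\le\frac{C\alpha^3}{n^3}.
\]
In particular, $H$ has infinitely many resonances, and they accumulate at $\Sigma$.
In case (a),
\[
\re E_{n0}=\Sigma-\frac{m_*}{2n^2}+\frac{4\alpha^3}{3\pi n^3}\big(\log\Lambda+O(1)\big),
\]
where $O(1)$ is bounded by an absolute constant.
\end{theorem}

In case (a) it is the Lamb shift which separates the $s$-level from the other
$n^2-1$ states of its shell. The $2s$-level yields an eigenvalue too, but we do not
show that it is non-real, since its golden rule width vanishes. We do not verify
\eqref{sep} for $b=0$ and $\ell\ge1$. In case (b), $\alpha_0$ depends on $L$ and $b$.

\subsection{Strategy of the Proof and Outline of the Paper}

We perturb around the dressed electron. An operator $T(p)$ attaches to the electron
the photon cloud of the translation invariant model, leaving out the photons whose
energy is below $H_f+|p|^{10/3}$. At low energy it intertwines that model with
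$\Sigma+p^2/2m_*+\tau H_f$, up to errors of order $\alpha(H_f^{11/10}+|p|^4)$. Its
commutator with $V$ decays like $|x|^{-8/5}$.

Such errors are small uniformly in $n$. The classical reason is that the integrals
of $|p|^4$ and $|x|^{-8/5}$ over the outer part of a Kepler orbit stay bounded as
the period tends to infinity. The quantum version is a weighted resolvent estimate,
which we prove with a Morawetz multiplier as in \cite{PV}. Related estimates at
zero energy are found in \cite{FS,IT}; we need them between the eigenvalues.

Dilating the electron would destroy these bounds, because semiclassical
non-self-adjoint operators have very large resolvents \cite{Da}. We therefore
dilate the photons and only the large electron momenta. This is a distortion in
momentum space, as in \cite{Na}. We show afterwards that the eigenvalues are those
of $H_\theta$.

The infrared cut off is removed scale by scale, following \cite{Pi,BFP,BBP}. At
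each step we assemble a parametrix from all the earlier eigenvectors, so the
constants do not grow. A first order correction in the soft field, of the kind
used in adiabatic theory \cite{TS}, deals with the marginal coupling. No
Pauli--Fierz transformation is needed.

Section~\ref{s:model} introduces the deformed operators. Section~\ref{s:atom}
states the estimates for the atom; their proofs are deferred to
Section~\ref{s:proofs}. Section~\ref{s:ir} contains the induction, and
Section~\ref{s:dress} applies it to the free electron. Section~\ref{s:par}
provides the induction basis for the atom. The two theorems are proved in
Sections~\ref{s:res} and~\ref{s:ryd}.

\section{Definition of the Model}\label{s:model}

From now on $g\in\CC$, $\beta\ge0$ and $\mu\in[\frac12,2]$ are independent
parameters, and $\ep=|g|+\beta$ is small. Unless stated otherwise, constants
depend only on $\Lambda$, $\vt$ and $\delta$. For $q\in\CC^3$ we write
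$q^2=q\cdot q$.

\subsection{The Fiber Hamiltonian}

Let $P_f$ be the field momentum and $\Omega$ the vacuum. The Lee--Low--Pines
transformation $e^{i\beta x\cdot P_f}$ commutes with the dilations. It turns
$H_\theta$ into $\sH(\tau p)+V(x/\tau)$, where
\[
\sH(q)=\tfrac12(q+\Pi)^2+\tau H_f,\qquad
\Pi=-\tau\beta P_f+gA_\tau,\qquad A_\tau=a^*(G_\tau)+a(\overline{G_\tau}),
\]
and $G_\tau(k)=\tau^{3/2}G(\tau k)$. The domain of $\sH(q)$ is that of
$\beta^2P_f^2+H_f$.

A superscript $\sigma$ means that only photons with $|k|\ge\sigma$ are kept. We
regard $\cF^\sigma$ as a subspace of $\cF$. When we work on $\cF^{\sigma'}$ with
$\sigma'\le\sigma\le1$, we write $\Pi_\sigma$ and $H_{f,\sigma}$ for the
contributions of the photons with $\sigma'\le|k|<\sigma$. The bound
$\|a(f)\psi\|\le\||k|^{-1/2}f\|\,\|H_f^{1/2}\psi\|$ and $|P_f|\le H_f$ give
\begin{equation}\label{soft}
\|\Pi_\sigma^{\,m}1(H_f<\sigma)\|\le(C\ep\sigma)^m\quad(m\le3),\qquad
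\|[H_f,\Pi_\sigma]1(H_f<\sigma)\|\le C\ep\sigma^2 ,
\end{equation}
where $\Pi_\sigma^{\,m}$ is any product of $m$ components. The contribution of
$gA_\tau$ to $\Pi_\sigma1(H_f<\sigma)$ is $O(|g|\sigma)$.

The group $O(3)$ acts on all our spaces so that $p$, $P_f$ and $A_\tau$ are
vectors. We call an operator \emph{covariant} if it intertwines these actions,
the parameter $q$ being transformed as well.

\subsection{Deformation of the Electron Momentum}

Fix a smooth $f:[0,\infty)\to[0,1]$ with $f=0$ on $[0,1]$ and $f=1$ on
$[2,\infty)$. For $p_0\ge4$ and $t\in[0,1]$ put
\[
\Theta_t(p)=\exp\big(-i\vt[\,t+(1-t)f(|p|/p_0)]\big)\,p,\qquad\Theta=\Theta_0 .
\]
We choose $\vt_0\le\pi/20$ so small that $\|D\Theta_t-1\|\le\frac1{10}$. Then
$\re(\Theta_t(p)-\Theta_t(p'))^2\ge\frac12|p-p'|^2$. The Fourier transform of $V$ is
\begin{equation}\label{Vhat}
\widehat V(\xi)=-4\pi\int_{b^2/4}^\infty e^{-s\xi^2}\,ds .
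\end{equation}
Let $V_{\Theta_t}$ be the operator on $L^2(\RR^3_p)$ with kernel
$(2\pi)^{-3}\widehat V(\Theta_t(p)-\Theta_t(p'))\det D\Theta_t(p')$. For
$|\nu|\le3$ define
\[
\HH_t^\sigma=\sH^\sigma(\Theta_t(p))+\nu V_{\Theta_t}.
\]
For $\nu=1$, $\HH_1^0$ is the dilated Hamiltonian. The operator $\sH^\sigma(q)$ is
symmetric for the bilinear form $(\psi,\psi')=\la\bar\psi,\psi'\ra_\cF$. Hence
$\HH_t^\sigma$ is symmetric for the non-degenerate bilinear form
\begin{equation}\label{bil}
\int(\psi(p),\psi'(p))\det D\Theta_t(p)\,dp .
\end{equation}
We also fix a smooth function $\chi$ with $\chi=1$ on $[0,\frac14]$ and $\chi=0$
on $[\frac12,\infty)$.

\section{Estimates for the Atom Hamiltonian}\label{s:atom}

Let $\se$ be an eigenvalue of $h=\frac12p^2+\mu V$ satisfying \eqref{gap}, and let
$P$ be its spectral projection. Note that $h\ge-2$. Choose $\omega=2^{-I}$ with
$32\,\omega\le\delta|\se|^{3/2}<64\,\omega$. Since $0\in\spec h$, we have
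$32\,\omega\le|\se|$. Define
\[
w(x)=\min\big(\la x\ra^{4/5},\omega^{-1/2}\big),\quad
\|\psi\|_Y=\|w\psi\|,\quad\|\psi\|_{Y'}=\|\psi/w\|,\quad
\|\psi\|_X=\|\la p\ra^2\psi\|_{Y'} .
\]
The same norms are used for $\cF$-valued functions. As a set, $Y=L^2$. We write
$r_*=\min(r^{11/10},r)$.

\begin{proposition}\label{coul}
Suppose that either
\begin{itemize}
\item[(i)] $\psi=(h-\se+\zeta)^{-1}\phi$, with $|\zeta|\ge\omega/2$ and
$-2\vt\le\arg\zeta\le-\vt/2$, or
\item[(ii)] $\psi=(h-\se+\zeta)^{-1}(1-P)\phi$, with $|\zeta|\le2\omega$.
\end{itemize}
Then
\[
\|\psi\|_X+\omega^{1/2}\|\psi\|+(\omega+|\zeta|_*)\|\psi\|_Y
+\big\||p|^4\la p\ra^{-2}\psi\big\|_Y\le C\|\phi\|_Y .
\]
Moreover $\|P\phi\|\le C\omega^{1/2}\|\phi\|_Y$, and every $\vp\in\Ran P$ satisfies
\begin{equation}\label{eigf}
\|\vp\|_X+\big\||p|^4\la p\ra^{-2}\vp\big\|_Y\le C\omega^{1/2}\|\vp\| .
\end{equation}
\end{proposition}

For a locally Lipschitz function $S(p)$ with values in the bounded operators on
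$\cF$ put
\[
[S]=\sup_p\big(\|S(p)\|+\min(|p|,1)\|\nabla S(p)\|\big).
\]

\begin{lemma}\label{mult}
The following bounds are uniform in $\omega$, in $p_0$ and in $K\in\RR^3$.
\begin{itemize}
\item[(i)] The operator $S(p)$ is bounded on $Y$, $Y'$ and $X$, with norm at most $C[S]$.
\item[(ii)] $V\la p-K\ra^{-1}$ and $V_\Theta\la p-K\ra^{-1}$ are bounded on $Y$.
\item[(iii)] $\|(V_\Theta-V)\chi(|p|/p_0)\|_{X\to Y}\le Cp_0^{-1/2}$.
\end{itemize}
\end{lemma}

\section{Removal of the Infrared Cut Off}\label{s:ir}

\subsection{Notation and Assumptions}

The argument of this section is used in two settings.
\begin{itemize}
\item[(F)] $\cK=\CC$, $\;H^\sigma(q)=\sH^\sigma(q)$, $\;\sN=1+\beta^2P_f^2+H_f$.
\item[(A)] $\cK=Y$, $\;H^\sigma(q)=\sH^\sigma(\Theta(p)+q)+\nu V_\Theta$,
$\;\sN=1+|p-\beta P_f|^2+H_f$.
\end{itemize}
In this section $\|\cdot\|$ is the norm of $\cK\otimes\cF$, and
$\tn\psi=\|\sN\psi\|$. For operators we write $\tn B=\|\sN B\|$. The operator
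$H^\sigma(q)\sN^{-1}$ is bounded. Let $v^\sigma=\nabla_qH^\sigma(q)$, with
$|q|\le1$. By Lemma~\ref{mult},
\[
\|v^\sigma\psi\|\le C\tn\psi,\qquad\tn{\psi\otimes\phi}\le C\tn\psi\,\|\phi\| ,
\]
if $\psi\in\cK\otimes\cF^\sigma$ and $\phi$ contains only photons below $\sigma$,
of total energy at most $3$. These constants do not depend on $p_0$ or $\omega$.
For $\sigma'\le\sigma$,
\begin{equation}\label{split}
H^{\sigma'}(q)=H^\sigma(q)+v^\sigma\cdot\Pi_\sigma+\tfrac12\Pi_\sigma^2+\tau H_{f,\sigma}.
\end{equation}

\begin{hypothesis}\label{hyp}
We are given $\sigma_0\in(0,1]$, $z_0\in\CC$, $M\ge1$, $\vr>0$, and a
finite-dimensional unitary representation $\cE$ of $O(3)$. There are covariant maps
$\iota:\cE\to\cK$ and $\iota':\cK\to\cE$ of norm at most $M$ with $\iota'\iota=1$.
With $\bP=\iota\iota'\otimes1(H_f<\sigma_0)$ the following holds.
\begin{itemize}
\item For each $\sigma\in[0,\sigma_0]$ there is a covariant operator $B$ on
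$\cK\otimes\cF^\sigma$ with
\[
\tn B\le M/\sigma_0,\qquad\|(H^\sigma(0)-z_0)B-(1-\bP)\|\le\vr .
\]
\item There is a covariant map $\Phi_{-1}:\cE\to\cK\otimes\cF^{\sigma_0}$ with
\[
\tn{\Phi_{-1}}\le M,\qquad\|\Phi_{-1}-\iota\otimes\Omega\|\le\vr,\qquad
\|(H^{\sigma_0}(0)-z_0)\Phi_{-1}\|\le\vr\sigma_0 .
\]
\end{itemize}
\end{hypothesis}

In the rest of this section constants may depend on $M$, but not on $\vr$,
$\sigma_0$ or $\dim\cE$. Put
\[
t_j=2^{-j},\qquad\sigma_j=t_j\sigma_0,\qquad1_j=1(H_f<\sigma_j),\qquad E_{-1}=z_0 .
\]
We construct maps $\Phi_j:\cE\to\cK\otimes\cF^{\sigma_j}$ and $E_j:\cE\to\cE$ with
\begin{equation}\label{eig}
H^{\sigma_j}(q)\Phi_j=\Phi_jE_j .
\end{equation}
A vector in $\Ran1_i$ has no photon above $\sigma_i$. So $\Phi_i\otimes1$ is defined
on $\cE\otimes\Ran1_i$. Let $J_i$ be this map or a correction of it, to be specified
below. On the space with a lower cut off $\sigma$ put
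\[
\sr_i=\big(H^\sigma(q)J_i-J_i(E_i+\tau H_f)\big)1_i,\qquad
\JJ_j=J_01_0+\sum_{0<i<j}(J_i-J_{i-1})1_i\quad(j\ge1),
\]
and $\JJ_0=(\Phi_{-1}\otimes1)1_0$. Thus $\JJ_j$ equals $J_i$ on
$\Ran(1_i-1_{i+1})$ for $i<j$, and it equals $J_{j-1}$ on $\Ran1_j$.

\subsection{Induction Step}

\begin{lemma}\label{step}
Assume Hypothesis~\ref{hyp}, and let $\Phi_i$, $E_i$, $J_i$ be given for $i<j$. Take
$\sigma=\sigma_j$ and $H=H^{\sigma_j}(q)$. Let $\Xi$ be the restriction of $\JJ_j$ to
$\cE\otimes\Omega$, and let $\sr=\|H\Xi-\Xi E_{j-1}\|$. Suppose that $\vr\le\eta$,
that $\sr\le\eta\sigma_j$, and that for some $z\in\CC$
\begin{gather}
|q|+\|E_{j-1}-z_0\|\le\eta\sigma_0,\qquad\sum_{0\le i<j}\|E_i-z\|/\sigma_i\le\eta,\label{c1}\\
\tn{\JJ_j-\JJ_0}\le\eta,\qquad
\Big\|\sum_{0\le i<j}\sr_iH_f^{-1}(1_i-1_{i+1})\Big\|\le\eta .\label{c2}
\end{gather}
If $\eta\le\eta_0(M)$, then \eqref{eig} has a solution with
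$\sigma_j\tn{\Phi_j-\Xi}+\|E_j-E_{j-1}\|\le C\sr$. It inherits the symmetries of the
data and their holomorphic dependence on parameters.
\end{lemma}

\begin{proof}
On $\cF^{\sigma_j}$ the operator $1_j$ projects onto the vacuum. Put
\[
\cB=B+\JJ_j(\tau H_f)^{-1}(1_0-1_j)\iota',\qquad Q=\iota'1_j .
\]
Then $\tn\cB\le C/\sigma_j$. We look for $U:\cE\to\cK\otimes\cF^{\sigma_j}$ such that
$\Phi_j=\Xi+\cB U$ and $E_j=E_{j-1}-QU$. Equation \eqref{eig} becomes
\begin{equation}\label{fix}
\cL U+(\cB U)(QU)=\Xi E_{j-1}-H\Xi,\qquad
\cL U:=H\cB U-\cB UE_{j-1}+\Xi QU .
\end{equation}
By Hypothesis~\ref{hyp} and the first condition in \eqref{c1}, the contribution of $B$
to $\cL U$ is $(1-\bP)U+O(\eta\|U\|)$. Let
$U_i=(\tau H_f)^{-1}(1_i-1_{i+1})\iota'U$. Then
\[
HJ_iU_i-J_iU_iE_{j-1}=J_i(1_i-1_{i+1})\iota'U+\sr_iU_i
+J_i\big((E_i-z)U_i-U_i(E_{j-1}-z)\big).
\]
We sum over $i<j$ and add $\Xi QU$. The first terms give
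$\JJ_j\iota'U=\bP U+O(\eta\|U\|)$. The others are $O(\eta\|U\|)$ by \eqref{c1} and
\eqref{c2}. Hence $\|\cL-1\|\le C\eta\le\frac12$.

The quadratic term in \eqref{fix} has Lipschitz constant $C\sr/\sigma_j\le C\eta$ on
the ball $\|U\|\le4\sr$. So \eqref{fix} is solved by a convergent iteration starting
at $U=0$, and the solution is unique in that ball. The iteration preserves symmetries
and holomorphy.
\end{proof}

In both applications below, $\|\Phi_j-\iota\otimes\Omega\|\le C\vr$. Hence $\Phi_j$ is
injective.

\subsection{An Irreducible Level}

\begin{lemma}\label{irr}
Assume Hypothesis~\ref{hyp} with $\cE$ irreducible. Let $\gamma=\frac12$, or let
$\dim\cE=1$ and $\gamma=\frac3{10}$. Let $\vr\le\vr_*(M)$ and $\ep\le\vr^2$, and put
$\vr_j=\vr\,\sigma_0t_j^\gamma$. Then \eqref{eig} has covariant solutions, holomorphic
in $|q|<\vr_j$, with
\begin{equation}\label{inc}
\sigma_j\tn{\Phi_j-\Phi_{j-1}}+\|E_j-E_{j-1}\|\le
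\begin{cases}C\vr\sigma_0,&j=0,\\ C\ep\sigma_jt_j^\gamma,&j\ge1.\end{cases}
\end{equation}
Let $J_j=\Phi_j\otimes1+\nabla\Phi_j\cdot\Pi_{\sigma_j}$. For $|q|<\vr_{j+1}$ and any
lower cut off,
\begin{equation}\label{Jest}
\|\sr_j\|\le C\ep\sigma_jt_j^\gamma,\qquad
\tn{(J_0-\Phi_0\otimes1)1_0}\le C\ep,\qquad
\tn{(J_j-J_{j-1})1_j}\le C\ep t_j^\gamma\quad(j\ge1).
\end{equation}
At $q=0$ the limits $\Phi=\lim\Phi_j$ and $E=\lim E_j$ exist. The map $\Phi$ is
injective, $E$ is a scalar with $|E-z_0|\le C\vr\sigma_0$, and $H^0(0)\Phi=E\Phi$.
Finally, $\Ran(H^0(0)-E)+\Ran\Phi$ is dense.
\end{lemma}

\begin{proof}
Lemma~\ref{step} gives the case $j=0$, with a constant $C_0$ in \eqref{inc}. Assume
that the left side of \eqref{inc} is at most $C_0\vr\sigma_lt_l^\gamma$ for all
$l<j$. Let $i<j$ and $|q|<\vr_{i+1}$. Cauchy's estimate, applied to each increment,
gives
\[
\tn{\nabla\Phi_i}\le C\sum_{l\le i}\frac{\vr t_l^\gamma}{\vr_l}\le\frac{C(1+i)}{\sigma_0},\qquad
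\|\nabla^2E_i\|\le C\sum_{l\le i}\frac{\vr\sigma_lt_l^\gamma}{\vr_l^2}\le\frac C{\vr\sigma_0}.
\]
By Schur's lemma $E_i(0)$ is a scalar, and so is the action of the inversion on $\cE$.
Covariance then gives $E_i(-q)=E_i(q)$. Therefore
\begin{equation}\label{vel}
\|\nabla E_i(q)\|\le Ct_i^\gamma,\qquad
\|E_i(q)-E_i(0)\|\le C\vr\sigma_0t_i^{2\gamma}.
\end{equation}
Differentiating \eqref{eig} gives
$H^{\sigma_i}\nabla\Phi_i+v^{\sigma_i}\Phi_i=\nabla\Phi_i\,E_i+\Phi_i\nabla E_i$.
We insert this into \eqref{split}. With $\Pi=\Pi_{\sigma_i}$, the term
$v^{\sigma_i}\Phi_i\cdot\Pi$ cancels, and
\[
\sr_i=\Big(\Phi_i\,\nabla E_i\cdot\Pi+\tfrac12\Phi_i\Pi^2
+\big(v^{\sigma_i}\cdot\Pi+\tfrac12\Pi^2\big)\nabla\Phi_i\cdot\Pi
+\tau\nabla\Phi_i\cdot[H_f,\Pi]\Big)1_i .
\]
By \eqref{soft}, $\|\sr_i\|\le C\ep\sigma_i(t_i^\gamma+(1+i)t_i)\le C\ep\sigma_it_i^\gamma$.
Also $\tn{\nabla\Phi_i\cdot\Pi\,1_i}\le C\ep(1+i)t_i$.

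These bounds give \eqref{c2} with $\eta=C\vr$, and $\sr\le C\ep\sigma_jt_j^\gamma$. For
\eqref{c1} take $z=E_{j-1}(q)$ if $\dim\cE=1$. Otherwise take $z=E_{j-1}(0)$ and use
\eqref{vel} with $2\gamma=1$. Lemma~\ref{step} now yields \eqref{inc} for $j$. Since
$C\ep\le C_0\vr$, the induction closes, and \eqref{Jest} follows from the bounds just
obtained.

At $q=0$ the $\Phi_j$ converge in $\tn\cdot$. By \eqref{split} and \eqref{soft},
$(H^0(0)-E_j)\Phi_j\to0$. This gives the eigenvalue equation.

For the last statement take $\sigma=0$. The limit $\JJ=\lim\JJ_j$ exists and equals
$\Phi$ on the vacuum. Define $Q$, $\cB$ and $\cL$ as in the proof of Lemma~\ref{step},
with $\JJ$, $E$, $\Phi$ and the vacuum projection in place of $\JJ_j$, $E_{j-1}$, $\Xi$
and $1_j$. They are defined on the dense set of vectors $U$ for which
$1(0<H_f<s)U=0$ for some $s>0$. The same estimates give
$\|\cL U-U\|\le\frac12\|U\|$. So the vectors $\cL U=(H^0(0)-E)\cB U+\Phi QU$ are dense.
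\end{proof}

\subsection{A Degenerate Level}

For a reducible $\cE$ we work at $q=0$ with $J_i=\Phi_i\otimes1$. We iterate only as
long as the cut off exceeds the splitting of the level.

\begin{lemma}\label{clus}
Let $\cE$ be multiplicity free. Let $\vr\le\vr_*(M)$ and $\beta,g_0\le\vr$. Assume
Hypothesis~\ref{hyp} for all $|g|<g_0$, with data holomorphic in $g$. Assume that
conjugation by $(-1)^{N_f}$, with $N_f$ the photon number, maps the data at $g$ to the
data at $-g$. Assume also that, at $g=0$, $H^{\sigma_0}(0)$ has no eigenvalue other
than $z_0$ within distance $\sigma_0/M$ of $z_0$.

Then \eqref{eig} has covariant solutions, holomorphic in $|g|<g_j:=g_0t_j^{1/2}$. On
this disc, and for any lower cut off, \eqref{c2} holds for the indices $j$ and $j+1$
with $\eta=C\vr$, and
\begin{equation}\label{cl1}
\|\sr_j\|\le C\ep\sigma_j,\qquad\|E_j-z_0\|\le C\vr\sigma_0|g|^2/g_0^2 .
\end{equation}
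The coefficients of $g^2$ in $E_j-z_0$ converge to an operator $F$ with
$\|F\|\le C\sigma_0/g_0^2$, and
\begin{equation}\label{cl2}
\|E_j-z_0-g^2F\|\le Cg_0^{-4}\sigma_0|g|^2\big(|g|^2/t_j+t_j^{1/2}\big).
\end{equation}
\end{lemma}

\begin{proof}
Lemma~\ref{step} gives $\Phi_0$ and $E_0$ with $\|E_0-z_0\|\le C\vr\sigma_0$. By Schur's
lemma $E_0$ is diagonal. So the last assumption gives $E_0=z_0$ at $g=0$. All $E_j$
are even in $g$, and the Schwarz lemma yields \eqref{cl1} for $E_0$. We show by
induction that
\begin{equation}\label{cl3}
\sigma_j\tn{\Phi_j-\Phi_{j-1}}+\|E_j-E_{j-1}\|\le C|g|\sigma_j\qquad(j\ge1,\ |g|<g_j).
\end{equation}
By evenness and the Schwarz lemma, \eqref{cl3} implies
\begin{equation}\label{cl4}
\|E_j-E_{j-1}\|\le C\sigma_0t_j^{1/2}|g|^2/g_0 .
\end{equation}
Summation gives the second bound in \eqref{cl1}.

Assume \eqref{cl3} below $j$, and let $|g|<g_j$. Then $\|E_i-z_0\|\le C\vr\sigma_j$ for
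$i<j$, which gives \eqref{c1} with $z=z_0$. Next, $|g|j\le Cg_0$, which gives the first
condition in \eqref{c2}. By \eqref{split},
\[
\sr_i=-\tau\beta\,v^{\sigma_i}\Phi_i\cdot P_f1_i+O(|g|\sigma_i+\ep^2\sigma_i^2).
\]
We have $\|v^{\sigma_i}\Phi_i-v^{\sigma_{i-1}}\Phi_{i-1}\|\le C|g|$ and
$\|P_fH_f^{-1}\|\le1$. Summation by parts therefore bounds the second expression in
\eqref{c2} by $C(\beta+|g|j+\ep^2)\le C\vr$. Finally $\sr\le C|g|\sigma_j$, because
$P_f\Omega=0$. So Lemma~\ref{step} gives \eqref{cl3} for $j$, and the same estimates
then give \eqref{c2} for $j+1$.

Let $F^{(j)}$ be the coefficient of $g^2$ in $E_j-z_0$. By \eqref{cl4},
$\|F^{(j)}-F\|\le C\sigma_0t_j^{1/2}/g_0$. The function $E_j-z_0-g^2F^{(j)}$ vanishes
to fourth order and is bounded by $C\sigma_j$ on $|g|<g_j$. It is therefore bounded by
$C\sigma_j|g|^4/g_j^4$. This proves \eqref{cl2}.
\end{proof}

\section{The Dressed Electron}\label{s:dress}

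In this section $\theta$ is any complex number with $|\theta|<2\vt_0$. In setting (F),
Hypothesis~\ref{hyp} holds for small $\ep$ with $\sigma_0=1$, $z_0=0$, $\cE=\CC$,
$\Phi_{-1}=\Omega$ and
\[
B=\big(\tfrac12\tau^2\beta^2P_f^2+\tau H_f\big)^{-1}1(H_f\ge1).
\]
We apply Lemma~\ref{irr} with $\gamma=\frac3{10}$ and a fixed $\vr$, on which the
constants may now depend. Thus $\sigma_j=2^{-j}$ and $\vr_j=\vr\sigma_j^{3/10}$. We
write $\Sigma_j(q)$ for $E_j(q)$. At $g=0$ the construction gives $\Phi_j=\Omega$ and
$\Sigma_j(q)=q^2/2$. So the Schwarz lemma in $g$ shows that
\[
\tn{\Phi_0-\Omega}+|\Sigma_0(q)-q^2/2|\le C|g| .
\]

Put $\Delta_0=\Sigma_0-q^2/2$ and $\Delta_l=\Sigma_l-\Sigma_{l-1}$ for $l\ge1$. These
functions are $O(3)$-invariant, and $|\Delta_l|\le C\ep\sigma_l^{13/10}$ on
$|q|<\vr_l$. Define
\[
\Sigma=\sum_l\Delta_l(0),\qquad\frac1{m_*}=1+\sum_l\partial_{q_1}^2\Delta_l(0).
\]
By Cauchy's estimate both series converge. Their sums are holomorphic in $(g,\theta)$
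and even in $g$, and $\Sigma,\,m_*-1=O(g^2)$. For $|q|<\vr_{i+1}$ we expand each
$\Delta_l$ to second order and obtain
\begin{equation}\label{disp}
\Big|\Sigma_i(q)-\Sigma-\frac{q^2}{2m_*}\Big|
\le C\ep\sum_{l\le i}\sigma_l^{13/10}\Big(\frac{\sigma_i}{\sigma_l}\Big)^{6/5}
+C\ep\sum_{l>i}\sigma_l^{13/10}\Big(\frac{\sigma_i}{\sigma_l}\Big)^{3/5}
\le C\ep\sigma_i^{6/5}.
\end{equation}

Fix $r_0\ge1$ and any dyadic number $\omega=2^{-I}\le1$. For $q\in\CC^3$ define
\[
\begin{array}{lll}
\sK(q)=q^2/2m_*+\tau H_f,&\sD(q)=\omega+(H_f)_*+|q|^4\la q\ra^{-2}&\text{on }H_f\le r_0,\\[1mm]
\sK(q)=\frac12(q-\tau\beta P_f)^2+\tau H_f,\quad&\sD(q)=1+|q-\tau\beta P_f|^2+H_f\quad&\text{on }H_f>r_0.
\end{array}
\]
We use the notation $[\,\cdot\,]$ also for functions on $\CC^3=\RR^6$.

\begin{proposition}\label{dress}
For $\sigma\le\omega$ there is a covariant family $T(q)$, $q\in\CC^3$, of operators on
$\cF^\sigma$, holomorphic in $g$, with the following properties.
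\begin{itemize}
\item[(i)] $T(q)-1$ vanishes for $|q|\ge1$ and on $\Ran1(H_f\ge1)$, and
$[\sN(T-1)]\le C\ep$.
\item[(ii)] $\sH^\sigma(q)T(q)=T(q)\big(\Sigma+\sK(q)\big)+\sW(q)\sD(q)$, with
$[\sW]\le C(r_0)\ep$.
\item[(iii)] If $\omega$ is as in Section~\ref{s:atom}, then
$\|VT(p)-T(p)V\|_{X\to Y}\le C\ep$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $\chi_i=\chi(|q|/\vr_{i+1})$ and $c_i=\chi_i1_i$, and define
\[
T=1+\sum_{i=0}^IT_i,\qquad T_0=(J_0-1)c_0,\qquad T_i=(J_i-J_{i-1})c_i .
\]
By \eqref{Jest} and Cauchy's estimate, $T_i$ is supported in $|q|\le\vr_i$, and its
derivatives of order $m$ satisfy $\tn{\partial^mT_i}\le C_m\ep\vr_i^{1-m}$. This
gives (i).

For (ii) write $T=1-c_0+\sum_{i<I}J_i(c_i-c_{i+1})+J_Ic_I$. Then
\[
\sW=(\sH^\sigma-\Sigma-\sK)(1-c_0)\sD^{-1}+\sum_{i<I}\sr_i'(c_i-c_{i+1})\sD^{-1}+\sr_I'c_I\sD^{-1},
\]
where $\sr_i'=\sr_i+J_i1_i(\Sigma_i-\Sigma-q^2/2m_*)$. The function $\sr'_i$ is
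holomorphic on $|q|<\vr_{i+1}$, and it is bounded by $C\ep\sigma_i^{6/5}$ by
\eqref{Jest} and \eqref{disp}. We split
\[
c_i-c_{i+1}=\chi_i(1_i-1_{i+1})+(\chi_i-\chi_{i+1})1_{i+1}.
\]
In the first piece $\sD\ge\sigma_{i+1}^{11/10}$. It contributes
$C\ep\sigma_i^{1/10}$, which is summable. In the second piece $|q|$ is comparable to
$\vr_i$, so $\sD\ge c|q|^4\ge c'\sigma_i^{6/5}$. For each $q$ only boundedly many such
pieces are non-zero, so they contribute $C\ep$. In the last term $\sD\ge\sigma_I$.
Applying $|q|\nabla$ does not change these bounds.

It remains to consider the first term of $\sW$. On $H_f\le r_0$ we have
$\sD\ge c\la q\ra^2$ on the support of $1-c_0$, and
\[
\sH^\sigma-\Sigma-\sK=q\cdot\Pi+\tfrac12\Pi^2+\tfrac12(1-m_*^{-1})q^2-\Sigma .
\]
On $H_f>r_0$ this difference equals
$gA_\tau\cdot(q-\tau\beta P_f)+\frac12g^2A_\tau^2-\Sigma$. In both cases the required
bound follows from the standard bounds on $A_\tau$. This proves (ii).

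For (iii) let $V_1$ be the potential with $b=1$. Then
$|V-V_1|\le\operatorname{erfc}(|x|)/|x|$, so $V-V_1$ is bounded from $X$ to $Y$. By (i)
and Lemma~\ref{mult}, its commutator with $T$ is $O(\ep)$. Next write
$T_i(p)=\int\check T_i(y)e^{-iy\cdot p}dy$ for real $p$. The derivative bounds give
$\|\check T_i(y)\|\le C\ep\vr_i^4(1+\vr_i|y|)^{-5}$. Hence
\[
\sum_i\int\|\check T_i(y)\|\,|y|^{4/5}dy\le C\ep\sum_i\vr_i^{1/5}\le C\ep .
\]
For $|x'|\le|x|$ and $|x-x'|=|y|$ we have
$|V_1(x)-V_1(x')|\le C\min(|y|,\la x\ra)/\la x\ra\la x'\ra$. Thus
$w(x)|V_1(x)-V_1(x')|w(x')\le C|y|^{4/5}$. So the commutator of $V_1$ with
$e^{-iy\cdot p}$ has norm at most $C|y|^{4/5}$ from $Y'$ to $Y$. This proves (iii).
\end{proof}

\begin{proposition}\label{mass}
The numbers $\Sigma$ and $m_*$ do not depend on $\theta$. For real $g$ they are real,
and for $\theta=0$ and small real $q$,
\begin{equation}\label{shell}
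\inf\spec\sH(q)=\Sigma+q^2/2m_*+O(|q|^4).
\end{equation}
Moreover, with $m_2=\frac23\int|G(k)|^2d_k^{-1}dk$,
\begin{equation}\label{second}
\Sigma=\tfrac12g^2\|G\|^2+O(g^4),\qquad1/m_*=1-m_2g^2+O(g^4).
\end{equation}
\end{proposition}

\begin{proof}
Let $g$, $\theta$ and $q\neq0$ be real. Then $\sH^\sigma(q)$ is self-adjoint, so
$\Sigma_j(q)$, $\Sigma$ and $m_*$ are real. Use Proposition~\ref{dress} with $\sigma=0$,
$r_0=1$ and $\omega$ comparable to $|q|^4$. The vector $T(q)\Omega$ is an approximate
eigenvector with error $O(|q|^4)$. This gives the upper bound in \eqref{shell}.

For $z\le\Sigma+q^2/2m_*-|q|^4$ we have $\Sigma+\sK-z\ge c\sD$. Hence
$(\sH-z)T(\Sigma+\sK-z)^{-1}=1+O(\ep)$. So $\sH(q)-z$ is onto, which gives the lower
bound. The left side of \eqref{shell} does not depend on real $\theta$. By holomorphy,
$\Sigma$ and $m_*$ do not depend on $\theta$ at all.

Finally, at $\theta=0$ the coefficient of $g^2$ in the isolated eigenvalue $\Sigma_j(q)$ is
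\[
\int_{|k|\ge\sigma_j}\Big(\tfrac12|G|^2-\frac{|q\cdot G|^2}{d_k-\beta q\cdot k}\Big)dk .
\]
Since the series defining $\Sigma$ and $1/m_*$ converge uniformly in $g$, this gives
\eqref{second}.
\end{proof}

\section{The Induction Basis for the Atom}\label{s:par}

We return to $\theta=i\vt$, and we let $\se$, $P$ and $\omega$ be as in
Section~\ref{s:atom}. We set
\[
\nu=\mu/m_*,\qquad z_0=\Sigma+\se/m_* .
\]
This choice keeps $h$ self-adjoint when $g$ is complex. The physical value $\nu=1$ is
recovered in Section~\ref{s:res}. Let $\cE=\Ran P$, with the norm
$\omega^{-1/2}\|\cdot\|$. Let $\iota:\cE\to Y$ be the inclusion, and let $\iota'=P$. By
Proposition~\ref{coul} both maps are bounded uniformly in $\se$.

We always assume $\beta p_0\le\frac18$ and $\beta r_0\le1$. Then, with $\sN$ as in
setting (A),
\begin{equation}\label{high}
\re\sK(\Theta_t(p))\ge c\big(\sD(\Theta_t(p))+\sN\big)\qquad\text{on }H_f>r_0 .
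\end{equation}
Indeed, for $|p|\ge2p_0$ we have $\sK=\frac12\tau^2(p-\beta P_f)^2+\tau H_f$. For
$|p|\le2p_0$ we expand the square. The cross term is at most $H_f/4$, and the three
other terms lie in a narrow sector around the positive axis.

\subsection{A Uniform Parametrix}

\begin{proposition}\label{par}
There is $M$, depending only on $\Lambda$, $\vt$ and $\delta$, with the following
property. For every $\vr>0$ there are $p_0$ and $\ep_0>0$, independent of $\se$, such
that for $\ep\le\ep_0$ Hypothesis~\ref{hyp} holds in setting (A) with
$\sigma_0=\omega$. The data are holomorphic in $g$, and conjugation by $(-1)^{N_f}$
changes $g$ into $-g$.
\end{proposition}

\begin{proof}
We evaluate $T$, $\sK$, $\sD$ and $\sW$ at $q=\Theta(p)$. Note that $|\Theta(p)|=|p|$
and $T(\Theta(p))=T(p)$. Put
\[
R=m_*(h-\se+m_*\tau H_f)^{-1}(1-\bP)\,1(H_f\le r_0),\qquad
\xi(p)=e^{2i\vt f(|p|/p_0)}-1 .
\]
Then $\Theta(p)^2(1+\xi)=p^2$. We apply Proposition~\ref{coul} for each value of $H_f$,
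with $\zeta=m_*\tau H_f$. This gives
\begin{equation}\label{R}
\|R\|_{Y\to X}+\|\sD R\|_{Y\to Y}\le C .
\end{equation}
Define
\[
B=T(1+\xi)R+\sK^{-1}1(H_f>r_0),\qquad\Phi_{-1}=T(1+\xi)\,\iota\otimes\Omega .
\]
On $H_f\le r_0$ we have $\sN\le C\sD/\omega$. So \eqref{R}, \eqref{high}, \eqref{eigf},
Proposition~\ref{dress}(i) and Lemma~\ref{mult} give $\tn B\le M/\omega$ and
$\tn{\Phi_{-1}}\le M$. Here $M$ does not depend on $r_0$ or $p_0$.

By Proposition~\ref{dress}(ii),
\begin{align}
(\HH_0^\sigma-z_0)T(1+\xi)R={}&T(1-\bP)1(H_f\le r_0)
+T(\tau H_f+\nu V-\se/m_*)\,\xi R+\sW\sD(1+\xi)R\notag\\
&+\nu(VT-TV)(1+\xi)R+\nu(V_\Theta-V)T(1+\xi)R .\label{id}
\end{align}
We estimate the five terms as operators on $Y\otimes\cF^\sigma$.
\begin{itemize}
\item The first term is $(1-\bP)1(H_f\le r_0)+O(\ep)$.
\item The function $\xi$ is supported in $|p|\ge p_0$, so $\|\la p\ra\xi R\|\le C/p_0$. By
Lemma~\ref{mult}(ii) the second term is $O(r_0/p_0)$.
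\item The third and fourth terms are at most $C(r_0)\ep$, by \eqref{R} and
Proposition~\ref{dress}.
\item In the fifth term we insert $\chi(|p|/p_0)+(1-\chi(|p|/p_0))$ in front of $T$. The
first part is $O(p_0^{-1/2})$ by Lemma~\ref{mult}(iii). In the second part $T=1$, and it
is $O(1/p_0)$ by Lemma~\ref{mult}(ii).
\end{itemize}
On $H_f>r_0$ we have $T=1$, and therefore
\[
(\HH_0^\sigma-z_0)\sK^{-1}=1+\sW\sD\sK^{-1}+(\nu V_\Theta-\se/m_*)\sK^{-1}.
\]
By \eqref{high} and Lemma~\ref{mult}(ii) with $K=\beta P_f$, the error here is at most
$C(r_0)\ep+Cr_0^{-1/2}$. We choose first $r_0$, then $p_0$, and then $\ep_0$, so that
the total error is at most $\vr$.

Finally, \eqref{id} holds with $\iota\otimes\Omega$ in place of $R$ and without the first
term. By \eqref{eigf}, the bound \eqref{R} holds for $\iota\otimes\Omega$ with $C\omega$
on the right. This gives the two remaining bounds on $\Phi_{-1}$.
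\end{proof}

\subsection{Return to the Dilated Hamiltonian}

\begin{lemma}\label{transfer}
Let $\ep$ be small, depending on $p_0$. Let $\sigma\le\omega$ and $|z-z_0|\le\omega$.
Then $\ker(\HH_0^\sigma-z)$ and $\ker(\HH_1^\sigma-z)$ are isomorphic as representations
of $O(3)$.
\end{lemma}

\begin{proof}
In this proof constants may depend on $\se$ and $p_0$, except in the next two sentences.
Let $q=\Theta_t(p)$. By \eqref{high} and $32\,\omega\le|\se|$ we have
$|\Sigma+\sK(q)-z|\ge c\,\sD(q)$, and so
$(\sH^\sigma(q)-z)T(\Sigma+\sK-z)^{-1}=1+O(\ep)$ by Proposition~\ref{dress}. Hence
$\sH^\sigma(q)-z$ is onto. It is symmetric for a non-degenerate bilinear form, so it is
also injective. Its inverse $\mathsf R(q)$ is holomorphic near all the contours. The
operators $\mathsf R_t=\mathsf R(\Theta_t(p))$ satisfy $\|\sN\mathsf R_t\|\le C$.

Split $\nu V=V'+V''$, where $V''$ is the part of the integral \eqref{Vhat} with
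$1/S\le s\le S$. Then $\widehat V''$ is entire. The deformed kernel of $V'$ is dominated
by the convolution kernel
\[
C\Big(\int_0^{1/S}+\int_S^\infty\Big)e^{-s|p-p'|^2/2}ds .
\]
This is the kernel of a potential whose $\la p-K\ra^2$-bound tends to zero as
$S\to\infty$, uniformly in $K$. We fix $S$ so that
$\|V'_{\Theta_t}\mathsf R_t\|\le\frac12$ for all $t$.

For $\psi\in L^2(\RR^3_p;\cF^\sigma)$ define the entire function
\[
(\mathcal V_t\psi)(q)=(2\pi)^{-3}\int\widehat V''(q-\Theta_t(p'))\,\psi(p')\det D\Theta_t(p')\,dp' .
\]
The contours are at bounded distance from each other, so $\widehat V''$ has Gaussian
decay between any two of them. Hence $\mathcal V_t\psi$ is bounded and square integrable
on each contour.

Let $\HH_0^\sigma\psi=z\psi$. Put $\mathsf u=\mathcal V_0\psi$ and
\[
\psi_t=-\sum_{m\ge0}\mathsf R_t(-V'_{\Theta_t}\mathsf R_t)^m(\mathsf u\circ\Theta_t).
\]
Then $\psi_0=\psi$, and
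$(\sH^\sigma(\Theta_t)+V'_{\Theta_t}-z)\psi_t=-\mathsf u\circ\Theta_t$.

We claim that $\mathcal V_t\psi_t$ does not depend on $t$. First restrict the integral
defining $V'$ to $1/S'\le s\le S'$, so that its kernel is entire. The $m$-th term of
$(\mathcal V_t\psi_t)(q)$ is then an absolutely convergent integral of a holomorphic
function over $m+1$ copies of the contour. The contours coincide for $|p|\ge2p_0$. By
Cauchy's theorem in the radial variables, applied to one variable at a time, the
integral does not depend on $t$. As $S'\to\infty$ the operators
$V'_{\Theta_t}\mathsf R_t$ converge in norm, and the claim follows.

Thus $V''_{\Theta_1}\psi_1=\mathsf u\circ\Theta_1$, which means
$\HH_1^\sigma\psi_1=z\psi_1$. The map $\psi\mapsto\psi_1$ is linear and covariant. The
same construction starting from $t=1$ is its inverse.
\end{proof}

\section{Existence of Resonances: Proof of Theorem~\ref{main}}\label{s:res}

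\subsection{The Second Order Shift}

At $g=0$ the operator $\HH_1^\sigma$ is unitarily equivalent to
$h_\theta+\tau H_f^\sigma$, where $h_\theta$ is the dilation of $h$. By the
Aguilar--Combes theorem \cite{AC}, $\se$ is an isolated eigenvalue of this operator for
$\sigma>0$. Its eigenspace is isomorphic to $\cE$. For $\sigma=\omega$ the rest of the
spectrum is at distance at least $\omega\sin\vt$ from $\se$.

Enlarge $M$ so that $M\ge2/\sin\vt$. By Proposition~\ref{par} and Lemma~\ref{transfer},
Lemma~\ref{clus} applies with $\sigma_0=\omega$. Here $\vr$ is as small as we wish, and
$g_0$ and the bound on $\beta$ depend on $\vr$ but not on $\se$. By Schur's lemma,
$E_j=\sum_\ell E_{j,\ell}P_\ell$, where $P_\ell$ projects onto angular momentum $\ell$
in $\cE$. We claim that
\begin{equation}\label{FF}
F=\sum_\ell F_\ell P_\ell .
\end{equation}

By Lemma~\ref{transfer}, $E_{j,\ell}$ is an eigenvalue of $\HH_1^{\sigma_j}$ with angular
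momentum $\ell$. For $g$ near zero it is therefore given by the Rayleigh--Schr\"odinger
series. Recall from \eqref{second} that $\nu=\mu(1-m_2g^2+O(g^4))$. So the coefficient
of $g^2$ in $E_{j,\ell}$ is
\[
-m_2\la\vp,\mu V\vp\ra+\int_{|k|\ge\sigma_j}\Big(\tfrac12G_\tau(k)^2
-\big\la u_{\bar\theta}(k),(h_\theta-\se+\tau|k|)^{-1}u_\theta(k)\big\ra\Big)dk ,
\]
where $u_\theta$ is the dilation of $u$. The resolvent is $O(1/|k|)$ as $k\to0$, so the
integral converges as $j\to\infty$. By the Aguilar--Combes argument its limit is
\[
\tfrac12\|G\|^2-\int\big\la u(k),(h-\se+|k|-i0)^{-1}u(k)\big\ra\,dk .
\]
The coefficient of $g^2$ in $z_0$ is $\frac12\|G\|^2-m_2\se$. Finally, by isotropy,
\[
m_2\big(\se-\la\vp,\mu V\vp\ra\big)=\tfrac12m_2\|p\vp\|^2=\int\|u(k)\|^2d_k^{-1}dk .
\]
This proves \eqref{FF}. Using one fixed admissible value of $\vr$, we conclude that
\begin{equation}\label{Fb}
|F_\ell|\le C\omega
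\end{equation}
for all $\se$ satisfying \eqref{gap}, all $\ell$, all $\mu$ and all small $\beta$.

\subsection{The Infrared Limit}

Now let $g=\alpha^{3/2}$ and $\beta=\alpha$, and let $\mu$ be the corresponding value of
$m_*$, so that $\nu=1$. By \eqref{sep} and \eqref{Fb},
\begin{equation}\label{sep2}
|F_{\ell'}-F_\ell+\tau r|\ge c_1(\omega+r)\qquad(\ell'\ne\ell,\ r\ge0),
\end{equation}
where $c_1$ does not depend on $\vr$. Let $K>g_0^{-2}$ be large, and choose $j$ with
$Kg^2\le t_j<2Kg^2$. Then $g<g_j$, and \eqref{cl2} gives
\begin{equation}\label{Ej}
\|E_j-z_0-g^2F\|\le Cg_0^{-4}\big(K^{-1}+K^{1/2}g\big)\,g^2\omega .
\end{equation}
We verify Hypothesis~\ref{hyp} a second time, with the data
\[
\sigma_0'=g^2\omega,\qquad z_0'=E_{j,\ell},\qquad\cE'=\Ran P_\ell,\qquad
\Phi_{-1}'=\Phi_j|_{\cE'} .
\]
The maps $\iota$ and $\iota'$ are replaced by $\iota P_\ell$ and $P_\ell\iota'$. Let
$\bP'$ be the corresponding projection. Put
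\[
\mathsf Q=(E_j-z_0'+\tau H_f)^{-1}\big(1_0-P_\ell\otimes1(H_f<\sigma_0')\big),\qquad
B'=B+\JJ_{j+1}\mathsf Q\,\iota' .
\]
If $K$ is large and $g$ is small, \eqref{sep2} and \eqref{Ej} give
$\|(H_f+\sigma_0')\mathsf Q\|\le C$. Hence $\tn{B'}\le M'/\sigma_0'$ and
$\tn{\Phi'_{-1}}\le M'$, where $M'$ does not depend on $\vr$ or $K$.

For $\sigma\le\sigma_0'$ we have
\begin{align*}
(H^\sigma(0)-z_0')B'={}&(H^\sigma(0)-z_0)B+\JJ_{j+1}\iota'(1-\bP')+(z_0-z_0')B\\
&+\sum_{i<j}\big(\sr_i+J_i(E_i-E_j)\big)(1_i-1_{i+1})\mathsf Q\,\iota'+\sr_j\mathsf Q\,\iota' .
\end{align*}
The first two terms add up to $1-\bP'+O(\vr)$. We bound the others by \eqref{c2} and
\eqref{cl1}, and obtain
\[
\big\|(H^\sigma(0)-z_0')B'-(1-\bP')\big\|\le C\big(\vr+g^2g_0^{-2}+K^{-1}g_0^{-2}+\ep K\big).
\]
Also $\|\Phi'_{-1}-\iota\otimes\Omega\|\le C\vr$ on $\cE'$, and
$\|(H^{\sigma_0'}(0)-z_0')\Phi_{-1}'\|\le C\ep\sigma_j\le C\ep K\sigma_0'$.

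Let $\vr'\le\vr_*(M')$ be given. We choose first $\vr$ (and with it $p_0$ and $g_0$),
then $K$, and then $\alpha_0$. In this way all these errors, and the coefficient of
$g^2\omega$ in \eqref{Ej}, become at most $\vr'$, and $\ep\le\vr'^2$. None of these
choices depends on $\se$.

Lemma~\ref{irr} with $\gamma=\frac12$ now gives an eigenvalue $E$ of $\HH_0^0$, with
$2\ell+1$ independent eigenvectors and
\[
|E-z_0-g^2F_\ell|\le C\vr'g^2\omega .
\]
For small $\vr'$ this is the asserted estimate. Through the form \eqref{bil}, each
eigenvector with eigenvalue $E$ defines a continuous functional which vanishes on
$\Ran(\HH_0^0-E)$. By the last statement of Lemma~\ref{irr}, such functionals form a
space of dimension at most $2\ell+1$. So the geometric multiplicity is $2\ell+1$.
Lemma~\ref{transfer} carries the result over to $H_\theta$. \qed

\section{The Rydberg Series: Proof of Theorem~\ref{ryd}}\label{s:ryd}

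For $b=0$ the eigenvalues of $h$ are $\se_n=-\mu^2/2n^2$. They satisfy \eqref{gap} with
$\delta=\frac13$, and $\omega$ is comparable to $n^{-3}$. For $\mu=1$ the radial
eigenfunctions are $R_{n\ell}=c_{n\ell}r^\ell\phi_{n\ell}(r)$, where
\cite[Section 3]{BS}
\[
\phi_{n\ell}(r)=e^{-r/n}\,{}_1F_1(\ell+1-n;2\ell+2;2r/n),\qquad
c_{n\ell}^2=\frac{4^{\ell+1}}{n^3(2\ell+1)!^2}\prod_{i=1}^\ell\Big(1-\frac{i^2}{n^2}\Big).
\]
The classical bound on Laguerre functions gives $|\phi_{n\ell}|\le1$. For $r\le\frac14$
the series alternates with decreasing terms, so $\phi_{n\ell}(r)\ge(1-r)^2\ge\frac12$.

\subsection{The Point Nucleus: Separation by the Lamb Shift}

\begin{lemma}\label{lamb}
Let $b=0$, $\Lambda\ge1$ and $\beta\Lambda\le1$, with $\beta$ small. Then for all $n$
and all $\ell<n$,
\[
F_\ell=\frac{4\mu^4}{3\pi n^3}\,\delta_{\ell0}\log\Lambda+O(n^{-3}),
\]
with an absolute constant in the error term.
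\end{lemma}

\begin{proof}
For $\Lambda=1$ this is \eqref{Fb}, used with $\vt=\vt_0$. We estimate the difference
$F_\ell(\Lambda)-F_\ell(1)$. Write $k=\rho\hat k$, $d=\rho+\beta^2\rho^2/2$,
$\psi=\varepsilon\cdot p\,\vp$ and $Q=h-\se-\beta\rho\,\hat k\cdot p$. The difference is
\[
\frac1{4\pi^2}\int_0^\infty\rho\,\big(e^{-2\rho^2/\Lambda^2}-e^{-2\rho^2}\big)
\int\big\la\psi,\big[d^{-1}-(Q+d-i0)^{-1}\big]\psi\big\ra\,d\hat k\,d\rho ,
\]
where $d\hat k$ includes the sum over polarizations.

We replace the interval $[0,3]$ by the path $0\to3e^{-i\pi/4}\to3$. This is allowed for
small $\beta$. Indeed, the real part of $\rho$ in $(p-\beta\rho\hat k)^2$ is removed by
a unitary transformation, and the imaginary part is a relatively small perturbation of
$h-\se+\rho-i0$. On the new path
$\|\la p\ra(Q+d)^{-1}\la p\ra\|\le C/|\rho|$. Now use
\[
d^{-1}-(Q+d)^{-1}=d^{-2}Q-d^{-2}Q(Q+d)^{-1}Q .
\]
We have $(h-\se)\psi=i\mu(\varepsilon\cdot\nabla V)\vp$, and
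$\la\psi,\hat k\cdot p\,\psi\ra=0$ by parity. Since $\Delta V=4\pi\delta_0$, an
integration by parts gives
\[
\int\la\psi,Q\psi\ra\,d\hat k=\frac{8\pi}3\,2\pi\mu|\vp(0)|^2=\frac{16\pi\mu^4}{3n^3}\,\delta_{\ell0}.
\]
This term yields the logarithm, up to $O(n^{-3})$.

By \eqref{eigf}, Sobolev's inequality and the eigenvalue equation,
$\||x|^{-5/4}\vp\|+\|p^2\vp\|\le Cn^{-3/2}$. Hardy's inequality then gives
$\|\la p\ra^{-3/4}(h-\se)\psi\|\le Cn^{-3/2}$. So on the complex path
$\la\psi,Q(Q+d)^{-1}Q\psi\ra=O(n^{-3}/|\rho|)$. The difference of the Gaussians is
$O(|\rho|^2)$ there, so the path contributes $O(n^{-3})$.

For $\rho\ge3$ we have $Q+d\ge c(|p-\beta k|^2+\rho)$. Hence
\[
\la Q\psi,(Q+d)^{-1}Q\psi\ra\le Cn^{-3}(\rho^{-1/4}+\beta\rho).
\]
The integral of this against $e^{-2\rho^2/\Lambda^2}d\rho/\rho$ over $[3,\infty)$ is at
most $C(1+\beta\Lambda)n^{-3}$.
\end{proof}

It follows that $\im\big(e^{i\vt}(F_0-F_{\ell'})\big)\ge n^{-3}$ for all $n$ and all
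$\ell'\ge1$, once $\Lambda\ge\Lambda_0(\vt)$. Since $e^{i\vt}\tau r$ is real, \eqref{sep}
holds for $\ell=0$.

\subsection{The Extended Nucleus: Separation by the Size Effect}

By scaling we may take $\mu=1$, at the cost of replacing $b$ by $\mu b$. Let $h_0$ be
the Coulomb Hamiltonian. Then $h=h_0+W$ with
$W=\operatorname{erfc}(|x|/b)/|x|\ge0$. Let $\vp^0$ be a normalized Coulomb eigenfunction
with quantum numbers $(n,\ell)$, and put $W_{n\ell}=\la\vp^0,W\vp^0\ra$. We have
\[
\int_0^\infty Wr^{2\ell+2}dr=\frac{b^{2\ell+2}\,\Gamma(\ell+\frac32)}{(2\ell+2)\sqrt\pi}.
\]
The bounds on $\phi_{n\ell}$ therefore give, for small $b$,
\begin{equation}\label{Wn}
W_{n\ell}\le Cb^{2\ell+2}n^{-3}\quad(\text{all }\ell),\qquad
W_{n\ell}\ge c_Lb^{2\ell+2}n^{-3}\quad(\ell\le L).
\end{equation}

For real $\lambda$ with $|\lambda-\se_n|\le2\omega$ let
$\bar R=(h_0-\lambda)^{-1}(1-P)$, where $P$ and $\omega$ refer to $h_0$ and $\se_n$. With
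$R_1=(h_0+1)^{-1}$ we have
\[
\bar R=(1-P)R_1+(\lambda+1)\bar RR_1=R_1(1-P)+(\lambda+1)R_1\bar R .
\]
Since $W\la x\ra^2\le Cb/|x|^2$, Hardy's inequality gives
$\|W^{1/2}R_1^{1/2}\|+\|W^{1/2}R_1\la x\ra\|\le Cb^{1/2}$. With Proposition~\ref{coul}
we get, uniformly in $n$,
\[
\|W^{1/2}\bar RW^{1/2}\|\le Cb,\qquad
\|\la x\ra^{-1}\bar RW^{1/2}\|+n^{-3/2}\|\bar RW^{1/2}\|\le Cb^{1/2}.
\]

Let $S=(1+W^{1/2}\bar RW^{1/2})^{-1}$. By the Feshbach--Schur formula, $\lambda$ is an
eigenvalue of $h$ with angular momentum $\ell$ if and only if $\ell<n$ and
\[
\lambda-\se_n=\la W^{1/2}\vp^0,S\,W^{1/2}\vp^0\ra .
\]
The right side is continuous and non-increasing in $\lambda$, and it lies between
$\frac12W_{n\ell}$ and $2W_{n\ell}$. So there is exactly one solution $\se_{n\ell}$, and
$\se_{n\ell}-\se_n$ lies between the same two numbers.

By \eqref{Wn}, for $b\le b_0(L)$ and $\ell\le L$ the eigenvalue $\se_{n\ell}$ satisfies
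\eqref{gap} with a $\delta$ that does not depend on $n$. Its eigenspace is irreducible,
so \eqref{sep} is void. The eigenvector is $\vp^0-\bar RW^{1/2}SW^{1/2}\vp^0$. After
normalization it satisfies
\begin{equation}\label{close}
\|\la x\ra^{-1}(\vp-\vp^0)\|\le Cb^{3/2}n^{-3/2}.
\end{equation}

\subsection{The Imaginary Part}

Let $P_{\se'}$ be the spectral projection of $h$ for the eigenvalue $\se'$. By \eqref{F},
\[
-\im F_\ell=\pi\sum_{\se'<\se}\int\|P_{\se'}u(k)\|^2\,\delta(\se'+|k|-\se)\,dk .
\]
All terms are non-negative, and we keep one. For $\ell\ge1$ we take the final level
$(n',\ell')=(\ell,\ell-1)$. For $\ell=0$ we take $(n',\ell')=(2,1)$. Then $\se-\se'$ is
bounded above and below by positive constants, uniformly in $n$. For the $2s$-level in
case (b) this follows from \eqref{Wn}.

The final eigenfunctions $\vp'$ decay exponentially, uniformly in $b$. By \eqref{eigf},
omitting the factor $e^{-i\beta k\cdot x}$ changes $P_{\se'}u(k)$ by $O(\beta n^{-3/2})$.
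Moreover $\la\vp',p\vp\ra=i(\se'-\se)\la\vp',x\vp\ra$. So it suffices to bound the radial
dipole integral from below by $cn^{-3/2}$. As $b\to0$, $\vp'$ converges to the Coulomb
eigenfunction in every polynomially weighted norm. In view of \eqref{close} it is thus
enough to consider $b=0$, after decreasing $b_0(L)$.

For $b=0$ and $\mu=1$ the integrals are explicit; see \cite[Section 63]{BS}. For $\ell\ge1$,
\[
\int_0^\infty R_{n\ell}R_{\ell,\ell-1}r^3dr
=c_{n\ell}\,c_{\ell,\ell-1}\frac{2(2\ell+1)!}\ell\,
\frac{(1/\ell-1/n)^{n-\ell-2}}{(1/\ell+1/n)^{n+\ell+2}} .
\]
For $\ell=0$ and $n\ge3$,
\[
\Big(\int_0^\infty R_{n0}R_{21}r^3dr\Big)^2=\frac{2^{15}n^9(n-2)^{2n-6}}{3(n+2)^{2n+6}} ,
\]
and for $n=2$ this square equals $27$. None of these integrals vanishes, and $n^{3/2}$
times their modulus has a positive limit as $n\to\infty$. Hence $-\im F_\ell\ge cn^{-3}$
for all the levels in Theorem~\ref{ryd}, provided $\beta$ is small.

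We now apply Theorem~\ref{main} with $\kappa$ small compared with $c$. Since $\Sigma$ and
$m_*$ are real, we obtain the bounds on $\im E_{n\ell}$. The statements on
$\re E_{n\ell}$ follow from $\se_n/m_*=-m_*/2n^2$, from \eqref{Fb} and \eqref{Wn}, and
from Lemma~\ref{lamb}. \qed

\section{Proofs of Section~\ref{s:atom}}\label{s:proofs}

\subsection{Proof of Lemma~\ref{mult}}

We have $Y=\la x\ra^{-4/5}L^2+\omega^{1/2}L^2$, with norms that are equivalent uniformly
in $\omega$. By interpolation, an operator which is bounded on $L^2(\RR^3_p)$ and on
$H^1(\RR^3_p)$ is therefore bounded on $Y$.

For $S(p)$ the bound on $H^1$ follows from Hardy's inequality in $p$. Passing to the
adjoint gives the bound on $Y'$, and hence on $X$. This proves (i).

The kernel of $V_\Theta$ is bounded by $C|p-p'|^{-2}$. The same holds after applying
$\nabla_p+\nabla_{p'}$, because $\|D\Theta(p)-D\Theta(p')\|\le C|p-p'|$. Now
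$|p-p'|^{-2}$ is the kernel of a multiple of $|x|^{-1}$. So Hardy's inequality in $x$
shows that $V_\Theta\la p-K\ra^{-1}$ is bounded on $L^2$ and on $H^1$. The same argument
applies to $V$. This proves (ii).

The kernel of $(V_\Theta-V)\chi(|p|/p_0)\la p\ra^{-2}$ is smooth and is supported in
$|p|\ge p_0\ge2|p'|$. Together with its derivatives of order at most one in each
variable, it is bounded by $C|p|^{-2}\la p'\ra^{-2}$. By the Hilbert--Schmidt bound, this
operator maps $H^{-1}(\RR^3_p)$ to $H^1(\RR^3_p)$ with norm at most $Cp_0^{-1/2}$. Since
$1\le w\le\la x\ra$, (iii) follows. \qed

\subsection{A Multiplier Estimate}

Write $r=|x|$ and $\mu V=-Z(r)/r$. Then $0\le Z\le2$ and $Z'\ge0$, and $Z\ge\frac13$ for
$r\ge1$.

We first record a gradient bound. Let $u\ge0$ be a bounded Lipschitz function, and let
$u_1\ge u+\la x\ra|\nabla u|$. Pair $(h-\se)\psi$ with $u^2\psi$. Use $\se<0$ and the
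consequence $2/r\le\frac14p^2+C\la x\ra^{-1}$ of Hardy's inequality. This gives, for
$\psi\in H^2$,
\begin{equation}\label{cacc}
\|\nabla(u\psi)\|+\|u\nabla\psi\|\le
C\|u_1\la x\ra^{-1/2}\psi\|+C\|u_1\la x\ra^{1/2}(h-\se)\psi\| .
\end{equation}

\begin{lemma}\label{mor}
For $\psi\in H^2$, $t\ge\omega$ and $|\zeta|\le t$,
\[
\|\psi\|_{Y'}\le C\|(h-\se+\zeta)\psi\|_Y+Ct^{1/2}\|\psi\| .
\]
\end{lemma}

\begin{proof}
Let $c_0$ be a small absolute constant. Put $\rho=c_1t^{-2/3}$, where $c_1\le1$ depends
on $\delta$ and is so small that $|\se|\rho\le c_0$. If $\rho\le1$ the claim is trivial,
so let $\rho>1$. Put $w_\rho=\min(\la x\ra^{4/5},\rho^{3/4})$. Then $w_\rho\le w$.

First let $\psi$ be supported in $r\le2\rho$, and put $\phi=(h-\se)\psi$. Define
\[
y(r)=r^{1/2}\big(1-c_2(1+r)^{-1/10}\big)+\rho^{-1/2}r,\qquad
\mathcal M=y\,\partial_r+\frac yr-\frac{y'}2 .
\]
Integration by parts gives
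\begin{align*}
2\re\la\phi,\mathcal M\psi\ra={}&\int\Big(\frac yr-y'\Big)|\nabla_\perp\psi|^2\\
&+\int\Big[\Delta\Big(\frac{y'}4-\frac y{2r}\Big)+\Big(\frac{2y'}r-\frac y{r^2}\Big)Z
+\frac{yZ'}r+2\se y'\Big]|\psi|^2 ,
\end{align*}
where $\nabla_\perp$ is the angular gradient. The identity extends from smooth functions
to $H^2$, since all coefficients are locally integrable and $H^2\subset L^\infty$.

For a small absolute constant $c_2$ we have $0<y'\le y/r$. The first term in the bracket
is $(\frac3{32}+O(c_2))r^{-5/2}$. The second term equals
\[
\Big(\tfrac15c_2\,r^{-1/2}(1+r)^{-11/10}+\rho^{-1/2}r^{-1}\Big)Z .
\]
The third term is non-negative. The last term is at least $-Cc_0\rho^{-1}r^{-1/2}$ on
$r\le2\rho$. For small $c_0$ it is absorbed by the first term when $r\le1$, and by
$\rho^{-1/2}Z/r$ when $r\ge1$. Hence
\[
\|\la x\ra^{-4/5}\psi\|^2\le C\|w_\rho\phi\|\,\|\mathcal M\psi/w_\rho\| .
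\]
Let $u=\la x\ra^{1/2}/w_\rho$ on the support of $\psi$. There
$|\mathcal M\psi|/w_\rho\le Cu(|\nabla\psi|+|\psi|/r)$ and $\la x\ra\le Cw_\rho^2$. By
Hardy's inequality and \eqref{cacc},
$\|\mathcal M\psi/w_\rho\|\le C\|\psi/w_\rho\|+C\|w_\rho\phi\|$. Since
$1/w_\rho\le\la x\ra^{-4/5}+\rho^{-3/4}$, we arrive at
\begin{equation}\label{mor2}
\|\psi/w_\rho\|\le C\|w_\rho(h-\se)\psi\|+C\rho^{-3/4}\|\psi\| .
\end{equation}

For general $\psi$ we apply \eqref{mor2} to $\chi(r/4\rho)\psi$. On $r\ge\rho$ we have
$w_\rho=\rho^{3/4}$. The commutator of $h$ with the cut off is supported in
$\rho\le r\le2\rho$. By \eqref{cacc}, the norm of $\nabla\psi$ on this annulus is at most
$C\rho^{-1/2}\|\psi\|+C\rho^{-1/4}\|w_\rho(h-\se)\psi\|$. So \eqref{mor2} holds for every
$\psi\in H^2$. The lemma follows, since $\rho^{3/4}|\zeta|+\rho^{-3/4}\le Ct^{1/2}$.
\end{proof}

\subsection{Proof of Proposition~\ref{coul}}

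\emph{Step 1.} Put $t=\omega+|\zeta|$. In case (i), the imaginary part of
$\la\psi,\phi\ra$ gives $t\|\psi\|^2\le C\|\phi\|_Y\|\psi\|_{Y'}$. Together with
Lemma~\ref{mor} this yields
\begin{equation}\label{lap}
\|\psi\|_{Y'}+t^{1/2}\|\psi\|\le C\|\phi\|_Y .
\end{equation}
For $\vp\in\Ran P$, Lemma~\ref{mor} gives $\|\vp\|_{Y'}\le C\omega^{1/2}\|\vp\|$. By
duality $\|P\phi\|\le C\omega^{1/2}\|\phi\|_Y$. As $w\le\omega^{-1/2}$, the projection $P$
is bounded on $Y$.

In case (ii) we may thus assume $P\phi=0$. The spectral theorem and case (i) give
\[
\|\psi\|\le C\|(h-\se+\tau\omega)^{-1}\phi\|\le C\omega^{-1/2}\|\phi\|_Y .
\]
By Lemma~\ref{mor}, \eqref{lap} holds in this case too.

In both cases $|\zeta|\,\|\psi\|\le C\|\phi\|$. The equation
$\frac12p^2\psi=\phi+(\se-\zeta-\mu V)\psi$ and the infinitesimal $p^2$-boundedness of $V$
near the origin then give $\|\psi\|_X\le C\|\phi\|_Y$. Moreover
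$\omega\|\psi\|_Y\le\omega^{1/2}\|\psi\|\le C\|\phi\|_Y$.

\emph{Step 2.} We show that $|\zeta|_*\|\psi\|_Y\le C\|\phi\|_Y$. By Step 1 only case (i)
needs an argument. Let $\rho=K\max(1,|\zeta|^{-2/3})$ with a large constant $K$, and let
$u=(1-\chi(r/4\rho))w$. The imaginary part of $\la u^2\psi,\phi\ra$ gives
\[
|\im\zeta|\,\|u\psi\|\le\|\phi\|_Y+\big\||\nabla u|\,\nabla\psi\big\| .
\]
We have $|\nabla u|\le Cw/r$, and $\nabla u$ is supported in $r\ge\rho$. By \eqref{cacc}
the last term is at most
\[
C\rho^{-3/2}\|\psi\|_Y+C\rho^{-1/2}\|\phi-\zeta\psi\|_Y
\le CK^{-1/2}|\zeta|\,\|\psi\|_Y+C\|\phi\|_Y .
\]
For large $K$ it follows that
\[
\|\psi\|_Y\le C|\zeta|^{-1}\|\phi\|_Y+C\rho^{4/5}\|\psi\| .
\]
For $|\zeta|\le1$ the last term is at most $C|\zeta|^{-31/30}\|\phi\|_Y$, by \eqref{lap}.
For $|\zeta|\ge1$ it is at most $C|\zeta|^{-1}\|\phi\|_Y$. This proves the claim.

\emph{Step 3.} Let $V_1$ be the potential with $b=1$. Put $S=\se-\zeta-\mu V_1$ and
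$\phi'=\phi-\mu(V-V_1)\psi$. By Step 1, $\|\phi'\|_Y\le C\|\phi\|_Y$, and
$\frac12p^2\psi=\phi'+S\psi$. For $|\zeta|\ge1$, Step 2 gives
$\|p^2\psi\|_Y\le C\|\phi\|_Y$, which suffices. For $|\zeta|\le1$ we use the equation twice:
\[
\tfrac14p^4\psi=\tfrac12p^2\phi'+S\phi'+S^2\psi-\nabla\cdot(\psi\nabla S)+\tfrac12\psi\Delta S .
\]
Since $\se^2\le C\omega$, we have
\[
|S|^2+|\nabla S|+|\Delta S|\le C\big(\omega+|\zeta|_*+\la x\ra^{-2}\big).
\]
Also $\|\la x\ra^{-2}\psi\|_Y\le\|\psi\|_{Y'}$. We apply $\la p\ra^{-2}$ and use
Lemma~\ref{mult}(i) together with Steps 1 and 2. This gives
$\||p|^4\la p\ra^{-2}\psi\|_Y\le C\|\phi\|_Y$.

Finally, \eqref{eigf} follows from case (i) with $\zeta=\tau\omega$ and
$\phi=\tau\omega\vp$, since $\omega\|\vp\|_Y\le\omega^{1/2}\|\vp\|$. \qed

\begin{thebibliography}{99}\small
\bibitem{AFFS} W.~K. Abou Salem, J. Faupin, J. Fr\"ohlich, I.~M. Sigal, On the theory of
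resonances in non-relativistic quantum electrodynamics and related models,
\emph{Adv. Appl. Math.} 43 (2009).
\bibitem{AC} J. Aguilar, J.~M. Combes, A class of analytic perturbations for one-body
Schr\"odinger Hamiltonians, \emph{Commun. Math. Phys.} 22 (1971), 269--279.
\bibitem{BBP} V. Bach, M. Ballesteros, A. Pizzo, Existence and construction of resonances
for atoms coupled to the quantized radiation field, \emph{Adv. Math.} 314 (2017), 540--572;
arXiv:1302.2829.
\bibitem{BCFS} V. Bach, T. Chen, J. Fr\"ohlich, I.~M. Sigal, The renormalized electron mass
in non-relativistic quantum electrodynamics, \emph{J. Funct. Anal.} 243 (2007).
\bibitem{BFP} V. Bach, J. Fr\"ohlich, A. Pizzo, Infrared-finite algorithms in QED: the
groundstate of an atom interacting with the quantized radiation field,
\emph{Commun. Math. Phys.} 264 (2006).
\bibitem{BFS1} V. Bach, J. Fr\"ohlich, I.~M. Sigal, Quantum electrodynamics of confined
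nonrelativistic particles, \emph{Adv. Math.} 137 (1998), 299--395.
\bibitem{BFS2} V. Bach, J. Fr\"ohlich, I.~M. Sigal, Spectral analysis for systems of atoms
and molecules coupled to the quantized radiation field, \emph{Commun. Math. Phys.} 207
(1999), 249--290.
\bibitem{BFFS} M. Ballesteros, J. Faupin, J. Fr\"ohlich, B. Schubnel, Quantum
electrodynamics of atomic resonances, \emph{Commun. Math. Phys.} 337 (2015); arXiv:1401.5708.
\bibitem{Be} H.~A. Bethe, The electromagnetic shift of energy levels, \emph{Phys. Rev.} 72
(1947).
\bibitem{BS} H.~A. Bethe, E.~E. Salpeter, \emph{Quantum Mechanics of One- and Two-Electron
Atoms}, Springer, 1957.
\bibitem{Da} E.~B. Davies, Semi-classical states for non-self-adjoint Schr\"odinger
operators, \emph{Commun. Math. Phys.} 200 (1999).
\bibitem{FS} S. Fournais, E. Skibsted, Zero energy asymptotics of the resolvent for a class
of slowly decaying potentials, \emph{Math. Z.} 248 (2004).
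\bibitem{FP1} J. Fr\"ohlich, A. Pizzo, On the absence of excited eigenstates of atoms in
QED, \emph{Commun. Math. Phys.} 286 (2009).
\bibitem{FP2} J. Fr\"ohlich, A. Pizzo, Renormalized electron mass in nonrelativistic QED,
\emph{Commun. Math. Phys.} 294 (2010).
\bibitem{Gr} M. Griesemer, Exponential decay and ionization thresholds in non-relativistic
quantum electrodynamics, \emph{J. Funct. Anal.} 210 (2004).
\bibitem{HS} C. Hainzl, R. Seiringer, Mass renormalization and energy level shift in
non-relativistic QED, \emph{Adv. Theor. Math. Phys.} 6 (2002).
\bibitem{HHH} D. Hasler, I. Herbst, M. Huber, On the lifetime of quasi-stationary states in
non-relativistic QED, \emph{Ann. Henri Poincar\'e} 9 (2008).
\bibitem{HL} D. Hasler, M. Lange, Resonances for atoms in dipole approximation of
non-relativistic QED, arXiv:2507.03805.
\bibitem{IT} K. Ito, T. Tagawa, Low energy resolvent estimates for slowly decaying
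attractive potentials, arXiv:2601.01102.
\bibitem{Na} S. Nakamura, Distortion analyticity for two-body Schr\"odinger operators,
\emph{Ann. Inst. H. Poincar\'e Phys. Th\'eor.} 53 (1990).
\bibitem{PV} B. Perthame, L. Vega, Morrey--Campanato estimates for Helmholtz equations,
\emph{J. Funct. Anal.} 164 (1999).
\bibitem{Pi} A. Pizzo, One-particle (improper) states in Nelson's massless model,
\emph{Ann. Henri Poincar\'e} 4 (2003).
\bibitem{Si} I.~M. Sigal, Ground state and resonances in the standard model of the
non-relativistic QED, \emph{J. Stat. Phys.} 134 (2009); arXiv:0806.3297.
\bibitem{Sp} H. Spohn, \emph{Dynamics of Charged Particles and Their Radiation Field},
Cambridge University Press, 2004.
\bibitem{TS} S. Teufel, H. Spohn, Semiclassical motion of dressed electrons,
\emph{Rev. Math. Phys.} 14 (2002).
\end{thebibliography}

\end{document}
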